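\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{introcor}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lm}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{rmk}[theorem]{Remark}
\newtheorem{set}[theorem]{Setting}
\newtheorem{ex}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\OO{{\mathcal O}}
\newcommand\ol{\overline}
\newcommand\wt{\widetilde}
\newcommand\Q{\mathbb Q}
\newcommand\Z{\mathbb Z}
\newcommand\CC{\mathbb C}
\newcommand\KK{\mathbb K}
\newcommand\PP{\mathbb P}
\newcommand\MM{\mathbf M}
\newcommand\eps{\varepsilon}
\newcommand\fl[1]{\lfloor #1\rfloor}
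\newcommand\ce[1]{\lceil #1\rceil}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\wgt}{wt}
\DeclareMathOperator{\Gal}{Gal}

\title[Plurigenera and quasi-abelian varieties]{The number of logarithmic plurigenera needed to characterize quasi-abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $V$ be a smooth complex quasi-projective variety whose dimension and logarithmic irregularity both equal $d$. We prove that if the first $Cd/\log\log d$ logarithmic plurigenera of $V$ equal $1$, where $C$ is an absolute constant, then the quasi-Albanese morphism is an isomorphism over the complement of a subset of codimension at least $2$. The order of growth $d/\log\log d$ is optimal. In particular, the dimension-free bound conjectured by Mendes Lopes, Pardini and Tirabassi does not exist.
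\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let $V$ be a smooth complex quasi-projective variety of dimension $d$. Choose a smooth projective compactification $X$ whose boundary $D$ has simple normal crossings. The following numbers depend only on $V$:
\begin{itemize}[label=-]
\item the \emph{log-plurigenera} $\ol P_m(V):=h^0(X,m(K_X+D))$;
\item the \emph{log-Kodaira dimension} $\ol\kappa(V):=\kappa(X,K_X+D)$;
\item the \emph{log-irregularity} $\ol q(V):=h^0(X,\Omega^1_X(\log D))$.
\end{itemize}
Integration of logarithmic $1$-forms gives the \emph{quasi-Albanese morphism} $a_V\colon V\to A(V)$ to a quasi-abelian variety of dimension $\ol q(V)$. If $\ol q(V)=d$ and $\ol\kappa(V)=0$, then $a_V$ is birational, by Iitaka \cite{Ii79} for surfaces and Kawamata \cite{Ka81} in general. For projective $V$, Chen and Hacon \cite{CH01} weakened the second assumption to $P_1=P_2=1$. For open surfaces one has the following.

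\begin{thm*}[Mendes Lopes--Pardini--Tirabassi, \cite{MPT}]
If $d=\ol q(V)=2$ and $\ol P_1(V)=\ol P_3(V)=1$, then $a_V$ is birational, and it is proper over the complement of a finite set.
\end{thm*}

The same authors show that $\ol P_3$ cannot be replaced by $\ol P_2$. They conjecture that the analogous statement holds in every dimension with $\ol P_k$ in place of $\ol P_3$, for some $k$ independent of $d$. We extend their theorem to all dimensions and find the order of growth of the best $k$.

\begin{thm}\label{Main}
There is an absolute constant $C$ for which the following hold.
\begin{itemize}
\item[(a)] Let $V$ be a smooth complex quasi-projective variety with $\dim V=\ol q(V)=d\ge3$. Assume that
\[
\ol P_1(V)=\ol P_k(V)=1\quad\text{for some}\quad k\ge \frac{Cd}{\log\log d}.
\]
Then $a_V$ is birational, and it is an isomorphism over the complement of a closed subset of $A(V)$ of codimension at least $2$.
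\item[(b)] For every $d\ge4$ there is a smooth quasi-projective $V$ with $\dim V=\ol q(V)=d$ such that $a_V$ is not dominant and
\[
\ol P_k(V)=1\quad\text{for all}\quad 1\le k\le\frac{d+1}{\ce{\log_2\log_2(d+1)}+1}.
\]
\end{itemize}
\end{thm}

Thus the conjecture is false, and (a) is optimal up to the value of $C$, which we do not determine. For affine varieties we obtain:

\begin{introcor}\label{affine}
Let $d\ge3$ and $k\ge Cd/\log\log d$. A smooth complex affine variety $V$ of dimension $d$ is isomorphic to $\mathbb G_m^d$ if and only if $\ol q(V)=d$ and $\ol P_1(V)=\ol P_k(V)=1$.
\end{introcor}

The closest earlier work is by Baudin and Tirabassi \cite{BT}. They prove that $k=2$ suffices if $a_V$ is generically finite onto its image, or if $q(X)\ge d-1$, and they state the existence of a bound depending on $d$ as a conjecture. By their first result, we only have to prove that $a_V$ is dominant.

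Suppose that the image of $a_V$ has codimension $c>0$, so that its general fibres have dimension $c$. We find a second logarithmic pluricanonical form in two ways. The Gauss map of the image gives one in degree $O(d/b+b^2)$ for every $b\le c$. Extension from a deep stratum of the boundary gives one in a degree that is doubly exponential in $c$ and independent of $d$. The two estimates cross when $c$ has order $\log\log d$.

The second estimate needs quantitative forms of two boundedness theorems, on pairs of general type \cite{HMX} and on indices of Calabi--Yau varieties \cite{O2}. Those papers give no rate of growth, so we prove the bounds we need. For this we use two recent preprints, on good minimal models \cite{O1} and on b-semiampleness \cite{BFMT}; their results are stated as Theorems \ref{gmm} and \ref{bsemi}. The first estimate and part (b) of Theorem \ref{Main} do not depend on them.

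In \S\ref{sec: prelim} we collect background material. The two quantitative bounds are proved in \S\ref{sec: level} and \S\ref{sec: CY}. In \S\ref{sec: dominant} we study the quasi-Albanese morphism and construct the examples, and in \S\ref{sec: main} we deduce Theorem \ref{Main}.

\medskip\noindent{\bf Notation.}
We work over $\CC$, except in parts of \S\ref{sec: CY}. Divisors have rational coefficients unless they are called integral, and we usually omit pull-backs from the notation. The denominator of $x\in\Q$ is $\den(x)$. \emph{Standard coefficients} are $1$ and $1-1/e$ with $e\in\Z_{>0}$. A \emph{rational fibration} is a dominant rational map with irreducible general fibres; we take the closures of its fibres. Constants implied by $O(\cdot)$ are absolute. We refer to \cite{Ko13} for singularities of pairs and to \cite{Laz} for multiplier ideals.

\section{Preliminaries}\label{sec: prelim}

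\subsection{Generalized pairs and minimal models}\label{ssec: gen}

\begin{theorem}[{\cite[Thm.~11.1]{O1}}]\label{gmm}
A projective lc pair with rational boundary and pseudo-effective log canonical divisor has a good minimal model.
\end{theorem}

\begin{theorem}[\cite{BFMT}]\label{bsemi}
Let $(X,\Delta)$ be a projective lc pair and $X\to Y$ a contraction with $K_X+\Delta\sim_{\Q,Y}0$. The moduli part of the canonical bundle formula is given by a semiample divisor on a birational model of $Y$.
\end{theorem}

For us a \emph{generalized pair} $(Y,B+\MM)$ consists of a normal projective variety $Y$, a divisor $B\ge0$, and a b-divisor $\MM$ given by a \emph{semiample} divisor $M$ on a higher model. We require the \emph{adjoint}
\[
H:=K_Y+B+\MM_Y
\]
to be $\Q$-Cartier. Here $K_Y$, $\MM$ and $H$ are actual divisors, not classes.

A log resolution $U\to Y$ is always chosen so that $M$ is defined on $U$ and all the divisors under discussion have snc support. We write $H=K_U+B_U+M$ and $a(E):=1-\ord_EB_U$. The pair is \emph{lc} if $a(E)\ge0$ for all $E$. To \emph{raise} $E$ is to replace its coefficient in the boundary by $1$. For an lc pair, raising all exceptional divisors on $U$ does not change $H^0(\fl{kH})$.

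Replacing $M$ by a general effective divisor in its $\Q$-linear class turns an lc generalized pair into an lc pair. So Theorem \ref{gmm} applies: $H$ is semiample if it is nef, and has an ample model if it is big. Relative models over a projective base are obtained by adding the pull-back of a sufficiently ample divisor.

If the pair is lc and $S$ is the normalization of a component of $\fl B$, adjunction gives an lc generalized pair on $S$ with boundary $B_S$. If a prime divisor of $S$ is not in $\fl{B_S}$, then $(Y,B)$ is plt at the generic point of its image. In particular no other component of $\fl B$ passes through that point.

\subsection{Quasi-abelian varieties and log maps}

Let $G$ be a quasi-abelian variety with compact part $A$ and linear part $\mathbb G_m^m$. We compactify it as $\ol G=\PP(\OO_A\oplus L_1\oplus\dots\oplus L_m)$ with $L_i\in\Pic^0(A)$. The boundary components $\Delta_0,\dots,\Delta_m$ are nef and numerically equivalent. Fix an ample integral divisor $\Lambda$ on $A$; then $\Delta_0+\Lambda$ is ample. Multiplication by $N$ extends to a finite map $[N]\colon\ol G\to\ol G$, with $[N]^*\Delta_j=N\Delta_j$ and $[N]^*\Lambda\equiv N^2\Lambda$.

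A \emph{log map} from $(Y,B+\MM)$ to $G$ is a rational map such that every prime divisor of $Y$ sent into $\ol G\setminus G$ is a component of $\fl B$.

\begin{lm}\label{flag}
Consider an lc generalized pair with pseudo-effective adjoint and a dominant log map to $G$. Raise the exceptional divisors on a log resolution mapping to $\ol G$. Let $(Y,B+\MM)$ be a minimal model over $\ol G$ or, if the adjoint is big, the ample model over $\ol G$. Then:
\begin{enumerate}[label=(\roman*)]
\item $H$ is nef, and the pull-backs $T_j$ of the $\Delta_j$ are supported on $\fl B$;
\item there are $Y=S_0,S_1,\dots,S_m$ such that $S_i$ is the normalization of a component of $\fl{B_{S_{i-1}}}$ and maps onto $\Delta_1\cap\dots\cap\Delta_i$;
\item on a log resolution $U$ there are divisors $E_1,\dots,E_m$ with $a(E_i)=0$, and nested components $W_i$ of $E_1\cap\dots\cap E_i$ mapping birationally to $S_i$.
\end{enumerate}
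\end{lm}
\begin{proof}
(i) The claim on $T_j$ holds on the resolution, and no divisor is extracted afterwards. Let $Y_N$ be the normalization of a component of $Y\times_{\ol G,[N]}\ol G$, with second projection $t_N$. The cover $Y_N\to Y$ is branched only along $\fl B$. So $H$ pulls back to the adjoint of an lc pair, and it is $t_N$-nef. By the bound on lengths of extremal rays \cite[Thm.~1.1]{Fu11}, $H+2\dim Y\cdot t_N^*(\Delta_0+\Lambda)$ is nef. Hence $H+\frac{2\dim Y}{N}(T_0+\Lambda)$ is nef for all $N$.

(ii) Take for $S_i$ a component of the preimage of $\Delta_i$ in $S_{i-1}$ dominating $\Delta_1\cap\dots\cap\Delta_i$, and normalize. By induction and the end of \S\ref{ssec: gen}, the preimage of $\Delta_j$ in $S_i$ lies in $\fl{B_{S_i}}$ for $j>i$.

(iii) Put $W_0=U$. The strict transform of $S_i$ on $W_{i-1}$ has coefficient $1$ in the restriction of $B_U-E_1-\dots-E_{i-1}$. So it is a component of $W_{i-1}\cap E_i$ for some $E_i$ with $a(E_i)=0$.
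\end{proof}

\subsection{Successive minima}\label{ssec: minima}

Let $L$ be a big $\Q$-Cartier divisor on a normal projective $n$-fold $Y$, and let $x$ be a very general point. Let $B_x(t)$ be the intersection of the supports of all effective $\Theta\sim_\Q L$ with $\mult_x\Theta>t$. Put
\[
\lambda_w(L):=\min\{t\ge0:\dim_xB_x(t)\ge w\},\qquad \eps(L):=\lambda_1(L),\qquad\tau(L):=\lambda_n(L).
\]
These are the successive minima of Ambro and Ito \cite{AI}, listed in increasing order. They are birational invariants of the section ring, and they do not decrease when an effective divisor is added to $L$. If $L$ is semiample, $\eps(L)$ is its Seshadri constant at $x$. By \cite[\S3]{AI} we have
\begin{equation}\label{mink}
\lambda_1\cdots\lambda_n\le\vol(L)\le n!\,\lambda_1\cdots\lambda_n.
\end{equation}
We also use the differentiation lemma of \cite{EKL}, in the form given in \cite[\S3]{AI}: if $W$ is a component of $B_x(t)$ through $x$, then
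\begin{equation}\label{diff}
\mult_W\Theta\ge\mult_x\Theta-t\quad\text{for all effective }\Theta\sim_\Q L.
\end{equation}
If $Y$ is smooth and $L$ is semiample, Nadel vanishing gives
\begin{equation}\label{adjoint}
\eps(L)>n+1\ \Longrightarrow\ |K_Y+\ce L|\text{ defines a generically finite map.}
\end{equation}

Let $W$ be a general fibre of a rational fibration of $Y$. We say that $L$ \emph{cuts out $W$ with multiplicity $\mu$} if $W$ is a component of the base locus of a subsystem of some $|\ell L|$ whose members have multiplicity at least $\ell\mu$ along $W$. In this case tie-breaking gives an effective $\Theta\sim_\Q tL$, with $t\le2n/\mu$, such that at the generic point of $W$ the pair $(Y,\Theta)$ is lc with a unique lc place, whose centre is $W$.

For such a centre we have Kawamata's subadjunction \cite[Thm.~8.6.1]{Ko07}. If $K_Y$ is $\Q$-Cartier, the restriction of $K_Y+\Theta$ to the normalization $W^\nu$ is equivalent to the sum of $K_{W^\nu}$, an effective discriminant and the push-forward of a nef divisor.

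The idea that a gap between the minima gives a fibration goes back to Nakamaye and to Hwang and Keum \cite{HK}.

\begin{lm}\label{gap}
Suppose that $L$ is semiample and big, and that $\lambda_{w+1}>3\lambda_w$. Then $Y$ has a rational fibration, preserved by all automorphisms fixing the class of $L$, whose very general fibre $W$ has dimension $w$, is cut out by $L$ with multiplicity $\lambda_{w+1}/3$, and satisfies
\[
L^w\cdot W\le3^nn!\,\lambda_w^w.
\]
\end{lm}
\begin{proof}
Put $s=\lambda_w$ and let $W$ be a $w$-dimensional component of $B_x(s)$ through $x$. It is also a component of $B_x(2s)$. A very general point $y$ of $W$ is very general in $Y$, and \eqref{diff} gives $B_y(s)\subseteq B_x(2s)$. So $W$ is the only component of $B_y(s)$ through $y$. Sending a very general point to this component defines the fibration.

For $j=n,\dots,w+1$ choose successively $\Theta_j\sim_\Q L$ with $\mult_x\Theta_j>2\lambda_j/3$, meeting properly at $x$. By \eqref{diff}, $\mult_W\Theta_j\ge\lambda_j/3$, and $W$ is a component of $\bigcap\Theta_j$. Since $L$ is nef, $(L^w\cdot W)\prod_{j>w}(\lambda_j/3)\le L^n$. Now apply \eqref{mink}.
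\end{proof}

\section{Pairs of general type via successive minima}\label{sec: level}

The bases of our Iitaka fibrations will have bounded denominators at each divisor. The least common multiple of these denominators would be too large for our purpose, so we work with the following local condition.

\begin{defn}
Let $p\ge2$ be an integer. An lc generalized pair $(Y,B+\MM)$ has \emph{level $p$} if there is a positive integer $q\le p$ such that, with $\beta(E):=\den(q\ord_EH)$:
\begin{itemize}
\item[(L1)] $\den(\ord_E\MM)\le p$ for every prime divisor $E$ over $Y$;
\item[(L2)] $a(E)\beta(E)\le1$ for every prime divisor $E$ on $Y$.
\end{itemize}
We denote by $r_n(p)$ the supremum of $\max\{1,1/\eps(H)\}$ over all pairs of level $p$ with $H$ big and $1\le\dim Y\le n$.
\end{defn}

\begin{theorem}\label{sesh}
One has $r_n(p)\le p^{O(10^n)}$.
\end{theorem}

\subsection{Preliminary steps}

Testing on monomial valuations shows that (L1) holds if and only if $M$ has Cartier index at most $p$ at each point of a log resolution. The level is preserved by raising a set of divisors on a log resolution that includes the exceptional ones. It is also preserved by passing to minimal or ample models, and by restricting to a general fibre of a morphism.

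Since $a(E)\equiv\ord_E(\MM-H)$ modulo $\Z$, for every $E$ over $Y$ we have
\begin{equation}\label{abeta}
\den(a(E)\beta(E))\le p^2.
\end{equation}
If $q$ divides $k$, the divisor $T\ge0$ is supported on $\fl B$ and $0<\delta\ll1$, then (L2) gives
\begin{equation}\label{round}
\ce{kH-B+\delta T}\le\fl{kH}.
\end{equation}

\begin{lm}\label{curves}
One has $r_1(p)\le(5p^5)^{16}$.
\end{lm}
\begin{proof}
Assume $0<\eps=\deg H<1/2$. A point with $\beta>1$ has coefficient at least $1/2$ in $B$, so there are $s\le4$ such points. Let $a_1\ge\dots\ge a_s$ be their log discrepancies, let $\beta_i$ be the corresponding values of $\beta$, and put $a_{s+1}=0$. Raising the last $s-j$ points shows that $\eps+\sum_{i>j}a_i$ has denominator at most $p^5\beta_1\cdots\beta_j$. Hence
\[
\max\{\eps,a_{j+1}\}\ge a_1\cdots a_j/(5p^5).
\]
Let $j$ be the first index with $a_{j+1}\le\eps$. By induction $a_i\ge(5p^5)^{-2^{i-1}}$ for $i\le j$, and so $\eps\ge(5p^5)^{-2^j}$.
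\end{proof}

\begin{lm}\label{adj}
Suppose that $(Y,B+\MM)$ has level $p$. Let $S$ be the normalization of a component of $\fl B$ with $\ord_S\MM=0$. Then $(S,B_S+\MM|_S)$ has level $p$, with the same $q$.
\end{lm}
\begin{proof}
Local Cartier indices do not increase under restriction, which gives (L1). Let $P$ be a prime divisor of $S$ with $a(P)>0$. At the generic point of its image the pair is plt, so $Y$ has there a cyclic quotient singularity of some order $e$. Every other prime divisor $E$ through this point restricts to $(k_E/e)P$ with $k_E\in\Z_{>0}$. The formula for the different gives
\[
0<a(P)\le\frac1e\Bigl(1-\sum_Ek_E(1-a(E))\Bigr).
\]
As $1-a(E)\ge1-1/\beta(E)$, at most one of these divisors has $\beta(E)>1$. Let $\beta$ be the largest $\beta(E)$. Then $a(P)\le1/(e\beta)$, and $\beta(P)$ divides $e\beta$.
\end{proof}

The next lemma plays the role of \cite[Thm.~4.2]{HMX}.

\begin{lm}\label{subadj}
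Let $(Y,B+\MM)$ have level $p$, dimension $n$ and nef adjoint. Let $W$ be a general fibre of a rational fibration, with $0<w=\dim W<n$. Suppose that a semiample big divisor $L$ cuts out $W$ with multiplicity $\mu$. Then a resolution $W'$ of $W$ carries a pair of level $p$ whose reduced boundary contains the preimage of $\fl B$, and whose adjoint $H'$ satisfies
\[
H'\ge H|_{W'},\qquad\vol(H')\le\Bigl(H+\frac{4np^2}{\mu}L\Bigr)^w\cdot W.
\]
\end{lm}
\begin{proof}
Let $W'$ be the general fibre on a log resolution $U$ on which the fibration is a morphism. Restricting $B_U$ and $M$ defines $a(P)$ and $\beta(P)$ for the prime divisors $P$ of $W'$. Raise those $P$ that have $a(P)\beta(P)>1$ or lie over $\fl B$. This gives a pair of level $p$ with
\[
H'=H|_{W'}+\sum_{P\text{ raised}}a(P)P.
\]
Take $\Theta\sim_\Q tL$ as in \S\ref{ssec: minima}. Since $K_U|_{W'}=K_{W'}$, subadjunction on $U$ shows that $\Theta|_{W'}-\sum\theta_PP$ is pseudo-effective, where $\sum\theta_PP\ge0$ is the discriminant of $(U,\Theta)$. We claim that if $P$ is not exceptional over $W^\nu$, then
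\begin{equation}\label{theta}
a(P)-\theta_P\le1/\beta(P),\quad\text{and}\quad a(P)-\theta_P\le0\ \text{ if $P$ lies over $\fl B$.}
\end{equation}
By \eqref{abeta}, this gives $a(P)\le2p^2\theta_P$ for each such $P$ that was raised. Thus $(H+2p^2\Theta)|_{W'}-H'$ becomes pseudo-effective after adding an effective divisor exceptional over $W^\nu$. The volume bound follows.

To prove \eqref{theta}, take a higher log resolution $\pi\colon U'\to Y$ containing the lc place $S$. Write $H+\Theta=K_{U'}+S+F+M$. Then $a(P)-\theta_P$ is the lc threshold of the pull-back of $P$ with respect to $(S,F|_S)$, over the generic point of $P$.

For $j\in\Z$ put $N_j=\ce{jqH-F}$. Kawamata--Viehweg vanishing gives $R^1\pi_*\OO(N_j-S)=0$, and \eqref{round} gives $\pi_*N_j\le jqH$. So, locally over $Y$, every section of $N_j|_S$ is the restriction of a rational function $u$ with $\dv u+jqH\ge0$.

Choose $j$ and $v\in\CC(W)$ with $\ord_P(\dv v+jqH)=-1/\beta(P)$. We may also ask $v$ to vanish to high order at the other divisors of $W^\nu$ with the same image in $Y$. If $a(P)-\theta_P>1/\beta(P)$, then $v$ is a section of $N_j|_S$ over the generic point of that image, a contradiction. For the second inequality take $j=0$ and $\ord_Pv=0$, and note that sections of $N_0$ vanish along $\fl B$.
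\end{proof}

\begin{prop}\label{pencil}
Let $(Y,B+\MM)$ have level $p$, positive dimension and big adjoint, and let $c\ge1$. Assume that:
\begin{itemize}
\item[(a)] $H$ is ample, $\fl B\ne0$ and $\dim Y=c+1$; or
\item[(b)] there is a dominant log map to a quasi-abelian variety $G$ with general fibres of dimension at most $c$.
\end{itemize}
Then $h^0(\fl{kH})\ge2$ for some $k\le10cp^2r_c(p^2)$. In particular $\tau(H)\ge1/k$.
\end{prop}
\begin{proof}
In case (b), if $G$ is a torus and the map is generically finite, forget one coordinate. Then pass to the ample model over $\ol G$ and use the notation of Lemma \ref{flag}. In case (a) put $m=1$, $A=0$ and $T_0=0$, and let $T_1=E_1=W_1$ be the strict transform of a component of $\fl B$. In both cases put $W_0=U$ and $W=W_m$. The general fibres of $W\to A$ have dimension at most $c$, and $\dim W>0$ if $A=0$.

\smallskip\noindent\emph{Step 1: $H$ is big on $W$, and $H+T_0$ is big on every $W_i$.}
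Only case (b) needs a proof. For small $\eta>0$, the divisor $H-\eta\Lambda$ is numerically equivalent to a $\Q$-Cartier divisor that is effective outside $\fl B$. This property passes from $S_{i-1}$ to $S_i$: add a multiple of $T_i-T_0\equiv0$ to remove the component along $S_i$, restrict, and use the end of \S\ref{ssec: gen}.

On $S_m$ the divisor $H$ is semiample, and it is ample over $A$. Suppose that its contraction has a general fibre $\Phi$ of positive dimension. Then $\Phi\to A$ is finite, so $K_\Phi$ is equivalent to an effective divisor. As $H|_\Phi\equiv0$, the boundary has no component on $\Phi$. So $-\eta\Lambda|_\Phi$ is numerically equivalent to an effective divisor, which is absurd. Finally, $T_0\equiv T_j$ is nef, so $H^{\dim W}\cdot T_0^{m-i}\cdot W_i\ge H^{\dim W}\cdot W>0$.

\smallskip\noindent\emph{Step 2: extension from $W$.}
Let $e\le p$ be the Cartier index of $M$ at the generic point of $W$, and let $u$ be a local equation of $eM$ there. Replace $\MM$ by $\MM-\frac1e\dv u$ and $q$ by $qe$. The new pair has level $p^2$, and $h^0(\fl{kH})$ is unchanged for $k$ divisible by the new $q$. By Lemma \ref{adj} every $S_i$ has level $p^2$, and so do the components of the general fibre of $S_m\to A$.

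Let $k$ be the least multiple of $q$ with $k-1>(c+1)r_c(p^2)$. For $0<\delta\ll1$ put
\[
N_i=(k-1)H+M+\delta\Bigl(T_0+\sum_{j>i}T_j\Bigr).
\]
For $i\ge1$, the divisor $N_i$ is nef and big on $W_{i-1}$, and its fractional part does not contain $W_i$. Moreover $\ce{N_{i-1}}-\ce{N_i}$ is effective and contains $E_i$ but not $W_{i-1}$. Kawamata--Viehweg vanishing therefore gives, for all $\alpha\in\Pic^0(A)$,
\[
h^0(W_{i-1},K_{W_{i-1}}+\ce{N_{i-1}}+\alpha)\ge h^0(W_i,K_{W_i}+\ce{N_i}+\alpha).
\]
By \eqref{round}, the push-forward of $K_U+\ce{N_0}$ is at most $\fl{kH}$.

If $A=0$, then $K_W+\ce{N_m}$ has two independent sections by \eqref{adjoint}, and we are done. If $A\ne0$, its direct image on $A$ is non-zero by \eqref{adjoint}. Its twists by $\Pic^0(A)$ have no higher cohomology, so they all have the same $h^0$. This number is positive because the Fourier--Mukai transform is an equivalence. Hence $|K_U+\ce{N_0}+\alpha|\ne\emptyset$ for all $\alpha$. Multiplying sections for $\alpha$ and $-\alpha$, with $\alpha$ varying, gives $h^0(\fl{2kH})\ge2$.
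\end{proof}

\subsection{Conclusion}

We compare $Y$ with the projective cone over it. The two have the same volume but different dimensions, and this forces a lower bound.

\begin{proof}[Proof of Theorem \ref{sesh}]
We use induction on $n$, starting from Lemma \ref{curves}. Let $n\ge2$ and write $r_w=r_w(p)$. The letter $\gamma$ denotes a number of size $p^{O(n^2)}$. We may assume that $H$ is ample.

\smallskip\noindent\emph{Step 1: two special classes of pairs.}
If $\lambda_{w+1}(H)>3\lambda_w(H)$, Lemmas \ref{gap} and \ref{subadj} give
\[
r_w^{-w}\le(1+12np^2/\lambda_{w+1})^w\,3^nn!\,\lambda_w^w.
\]
So $\min\{1,\lambda_{w+1}\}\le\gamma r_w\lambda_w$ for all $w<n$, and
\begin{equation}\label{roundness}
\eps(H)\ge\frac{\min\{1,\tau(H)\}}{\gamma^nr_1\cdots r_{n-1}}.
\end{equation}
If $\fl B\ne0$, Proposition \ref{pencil}(a) now gives $\eps(H)\ge1/r'$, where
\[
r':=\gamma^{n+1}r_{n-1}(p^2)\,r_1\cdots r_{n-1}.
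\]
Next define $r_n^0$ like $r_n$, using only pairs with a generically finite dominant log map to a torus. The pairs that Lemma \ref{subadj} produces from these again have such a map. So Proposition \ref{pencil}(b) with $c=1$ and the proof of \eqref{roundness} give $r^0_n\le\gamma^{n+1}r^0_1\cdots r^0_{n-1}$. Hence $r_n^0\le p^{O(2^n)}$.

\smallskip\noindent\emph{Step 2: the cone.}
Put $Q=qH$ and $R_j=H^0(\fl{jQ})z^j$. If $\tau(Q)>1$, then \eqref{roundness} already gives a bound stronger than \eqref{recursion} below. So assume $\tau(Q)\le1$.

Let $\pi\colon\widehat Y\to Y$ be the Seifert $\PP^1$-bundle of $Q$. It has two disjoint sections $Y_0,Y_\infty$, with $\dv z=Y_0-Y_\infty+\pi^*Q$. The divisor $L=Y_\infty$ is semiample, $H^0(mL)=\bigoplus_{j\le m}R_j$, and $L^{n+1}=Q^n$.

The product pair on $U\times(\PP^1,0+\infty)$ induces a crepant lc pair on $\widehat Y$, with adjoint $\pi^*H$ and with $Y_0,Y_\infty$ in the reduced boundary. For a prime divisor $E$ of $Y$ we have $\pi^*E=\beta(E)E'$, where $a(E')=\beta(E)a(E)\le1$ and $\beta(E')=1$. So this pair has effective boundary and level $p$.

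From now on $\lambda_w=\lambda_w(L)$. Differentiating a section of $mL$ at most $m$ times in $z$ isolates its top homogeneous component. Hence $\lambda_{n+1}\le1+\tau(Q)\le2$.

\smallskip\noindent\emph{Step 3: $\lambda_{w+1}\le\gamma r_w\lambda_w$ for $w<n$, and $\lambda_{n+1}\le\gamma r'\lambda_n$.}
We may assume $\lambda_{w+1}>3\lambda_w$. Let $W$ be given by Lemma \ref{gap}.

Suppose first that $\pi|_W$ is generically finite onto its image. The adjoint $H'$ of Lemma \ref{subadj} is then big. Since $L-H$ is equivalent to an effective divisor, $\vol(H')\le(\gamma\lambda_w/\lambda_{w+1})^w$. If $w<n$, then $\vol(H')\ge r_w^{-w}$. If $w=n$, the reduced boundary of $W'$ supports the big divisor $Y_\infty|_{W'}$, so it is not entirely contracted on the ample model. Thus $\vol(H')\ge(r')^{-n}$.

Otherwise $W$ is the preimage of a general fibre $W_Y$ of a rational fibration of $Y$, and $Q^{w-1}\cdot W_Y=L^w\cdot W\le\gamma\lambda_w^w$. If $w=1$, this says $\lambda_1\ge1/\gamma$, which is enough. If $w>1$, taking homogeneous components shows that $Q$ cuts out $W_Y$ with multiplicity $\lambda_{w+1}/3$. Lemma \ref{subadj} on $Y$ then gives $\lambda_{w+1}\le\gamma r_{w-1}\lambda_w$.

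\smallskip\noindent\emph{Step 4: $\lambda_1\le\gamma r^0_n\,\eps(H)$.}
Let $m=\fl{(n+2)/\lambda_1}+1$. Apply \eqref{adjoint} to $mL+(q-1)H+M$ on a log resolution of $\widehat Y$. It shows that the integral divisor $mL+\pi^*Q$ defines a generically finite map. So there are algebraically independent elements $u_i\in R_{d_i}$, $0\le i\le n$, with $1\le d_i\le m+1$.

Let $\Gamma\sim(\sum d_i)Q$ be the sum of their divisors of zeros on $Y$. Each component $E$ of $\Gamma$ has coefficient at least $1/\beta(E)\ge a(E)$. Raise these components and all exceptional divisors on a log resolution. The new adjoint $H''$ is at most $H+\Gamma$ plus an exceptional divisor. The functions $u_i^{d_0}/u_0^{d_i}$ define a generically finite dominant log map to $\mathbb G_m^n$. Therefore
\[
1/r_n^0\le\eps(H'')\le\eps(H+\Gamma)\le\gamma\,\eps(H)/\lambda_1.
\]

\smallskip\noindent\emph{Step 5.}
By \eqref{mink}, $\eps(H)^n\le L^{n+1}\le(n+1)!\,\lambda_1\cdots\lambda_{n+1}$. Steps 3 and 4 bound each of these $n+1$ minima by a multiple of $\eps(H)$. Dividing by $\eps(H)^{n+1}$, we get
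\begin{equation}\label{recursion}
1/\eps(H)\le p^{O(n^4)}\,(r^0_n)^{n+1}\,r'\prod_{w<n}r_w^{\,n+1-w}.
\end{equation}
Thus, if $r_w(p)\le p^{e_w}$ for all $p$ and all $w<n$, we can take
\[
e_n=O(n2^n)+\sum_{w<n}(n-w+4)e_w.
\]
Since $\sum_{i\ge1}(i+4)10^{-i}<1$, this gives $e_n=O(10^n)$.
\end{proof}

\section{Denominators in degenerations of Calabi--Yau pairs}\label{sec: CY}

Let $\KK$ be the fraction field of the henselization of $\CC[t]$ at $0$. A variety over $\KK$ is a family over a punctured germ of a curve, and $\Gal(\ol\KK/\KK)=\widehat\Z$. All varieties over $\KK$ are projective and geometrically integral. The \emph{weight} of a logarithmic $q$-canonical form $\phi$ on such a variety is
\[
\wgt(\phi):=\inf_E\frac{\ord_E(\phi\wedge(dt/t)^q)+q}{\ord_Et},
\]
where $E$ runs over the components of special fibres of normal models. This is the minimal weight of Kontsevich and Soibelman.

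Suppose that $\phi$ generates $q(K_F+D)$ for a dlt pair $(F,D)$. By \cite{HX}, after a crepant modification there is a $\Q$-factorial dlt model $(\mathcal X,\mathcal D+X_{0,\rm red})$ with $\Q$-trivial adjoint. On it
\begin{equation}\label{model}
\dv(\phi\wedge(dt/t)^q)+q(\mathcal D+X_{0,\rm red})=\wgt(\phi)X_0.
\end{equation}
The ramification formula and adjunction on such models give the following standard properties (cf.\ \cite{FG}):
\begin{itemize}[label=-]
\item $\wgt(u\phi^k)=\ord u+k\wgt(\phi)$ for $u\in\KK^*$;
\item a base change of degree $e$ multiplies the weight by $e$;
\item the weight is additive on products;
\item it is unchanged by generically finite pull-back, and by taking the residue along an lc centre of $(F,D)$.
\end{itemize}

\begin{lm}\label{cbf}
In the setting of Theorem \ref{bsemi}, suppose that $\Delta$ has standard coefficients. Let $\phi$ generate $q(K_X+\Delta)$ on the generic fibre. Assume that $q\le p$, and that $\den(\wgt(\phi)/q)\le p$ along a general curve germ transversal to any divisor over $Y$. Then $Y$ carries a pair of level $p$ with $K_X+\Delta\sim_\Q H$ and $H^0(\fl{kH})=H^0(\fl{k(K_X+\Delta)})$ whenever $q\mid k$.
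\end{lm}
\begin{proof}
Let $\eta$ be a rational top form on $Y$. Define $H$ by asking that its pull-back be $\frac1q\dv(\phi\wedge\eta^q)+\Delta$, and write $H=K_Y+B+\MM_Y$ by the canonical bundle formula. The definition of the discriminant gives $\ord_E\MM=\wgt(\phi)/q$, whence (L1).

Let $E'\subset X$ be a divisor dominating $E\subset Y$, with multiplicity $m$ in the pull-back of $E$. If $E'$ has coefficient $1$ in $\Delta$, then $a(E)=0$. If it has coefficient $1-1/e$, then $a(E)\le1/(em)$ and $\beta(E)$ divides $em$.
\end{proof}

A \emph{Calabi--Yau pair} is an lc pair $(F,D)$ with $D$ reduced and $K_F+D\sim0$. We denote a generator by $\omega_F$. The \emph{coregularity} is the dimension of the minimal lc centres on a geometric dlt model, counting $F$ itself as a centre. It is unchanged by crepant generically finite maps, and by passing to an lc centre of a dlt model \cite[\S4.4]{Ko13}.

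Consider the Calabi--Yau pairs over $\KK$ that map onto $A\times\operatorname{Spec}\KK$, for some complex abelian variety $A$ (possibly $0$), and have coregularity at most $\dim A+n$. Let $J(n)$ be the supremum of $2$ and of the numbers $\den(\wgt\omega_F)$ for these pairs.

\begin{theorem}\label{denom}
There is an absolute constant $C_0$ such that $\log_2J(n)\le C_0^{\,n+1}$ for all $n\ge0$.
\end{theorem}

The plan of the proof comes from \cite{O2}. That paper degenerates the Beauville--Bogomolov factors separately, and bounds a cyclic group of automorphisms by studying diagonal quotients of self-products. We use a Wronskian in place of its Frobenius argument, and Theorem \ref{sesh} to control the constants.

\begin{rmk}\label{twist}
Let $g$ be an automorphism of finite order $e$ of a complex Calabi--Yau pair of coregularity at most $n$, with $g^*\omega_F=\zeta\omega_F$. Twisting the constant family by $g$ gives a pair over $\KK$ with generator $t^{a/e}\omega_F$, where $\den(a/e)$ is the order of $\zeta$. So this order is at most $J(n)$.
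\end{rmk}

\subsection{Automorphisms}

\begin{prop}\label{auto}
There is an absolute constant $C_1$ with the following property. Let $F$ be a complex projective $n$-fold, $n>0$, with canonical singularities, $K_F\sim0$ and $h^1(\OO_F)=0$. If $g$ has finite order and $g^*\omega_F=\zeta\omega_F$, then $\zeta$ has order at most $J(n-k)^{C_1^k}$ for some $1\le k\le n$.
\end{prop}
\begin{proof}
\emph{Step 1: a minimal fibration.}
Let $G=\langle g\rangle$, and replace $F$ by an equivariant $G\Q$-factorial terminal model. Let $k$ be the least positive Iitaka dimension of a $G$-invariant effective divisor. Apply Theorem \ref{gmm} on $F/G$, with a small multiple of the movable part of such a divisor added to the boundary. After equivariant flops we get an equivariant contraction $F\to Y$ with $\dim Y=k$.

Let $\ol G$ be the image of $G$ in $\operatorname{Aut}Y$, and put $N=|\ol G|$. Let $q$ be the order of $\zeta^N$. Since $g^N$ acts on the general fibre, Remark \ref{twist} gives $q\le J(n-k)$. It remains to bound $N$.

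Let $\phi$ be a generating $q$-canonical form on the generic fibre of $F/G\to Y/G$. Extracting its $q$-th root gives a geometrically integral Calabi--Yau variety of dimension $n-k$. So $\den(\wgt(\phi)/q)\le J(n-k)$ along every curve germ whose generic point maps to a suitable dense open subset of $Y/G$. Put $p=J(n-k)^2$.

Let $L$ be ample on $Y/G$, of volume $v$. Let $Z=(Y\times Y)/\ol G$ be the diagonal quotient, and let $L_Z$ be the sum of the two pull-backs of $L$. Then $L_Z^{2k}\ge Nv^2$.

\smallskip\noindent\emph{Step 2: $\tau(L_Z)\le R\,\eps(L_Z)$ with $R=p^{O(k100^k)}$.}
Suppose $\lambda_{w+1}(L_Z)>3\lambda_w(L_Z)$, and let $Z\dashrightarrow T$ and $W$ be as in Lemma \ref{gap}. The fibration is preserved by $G\times G$ and by the exchange of the factors. So an invariant very ample system on a model of $T$ gives a movable divisor $\Sigma$ on $F\times F$ with invariant class. As $h^1(\OO_F)=0$, this class is the sum of the two pull-backs of one $G$-invariant class on $F$. By the choice of $k$ we get $\kappa(\Sigma)\ge2k$. Also, $\Sigma$ is dominated by the pull-back of an ample divisor of $Z$. So the sections of its multiples come from $Y\times Y$ and define a generically finite map there.

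Take an equivariant resolution of $F\times F$ mapping to $T$. Let $W'$ be a component of its very general fibre, and let $\wt W\subset F\times F$ be the image of $W'$. The sections above restrict to functions on $W'$ with poles only along exceptional divisors. Since $F\times F$ is terminal, all these divisors occur in the effective divisor $K_{W'}$. The general fibres of $W'\to Y\times Y$ have Kodaira dimension $0$. Hence this map is birational to the Iitaka fibration of $W'$.

Divide $W'$ by its stabilizer in the diagonal group $G$, with the usual standard boundary, and pass to a good minimal model. Apply Lemma \ref{cbf} with the product of the two pull-backs of $\phi$. We get a pair of level $p$, with ample adjoint $H$, on a birational model of $W$. On a higher model of $W'$, the divisor $K_{W'}-H$ is $\Q$-effective.

On the other hand, $L_Z$ cuts out $W$ with multiplicity $\lambda_{w+1}/3$. Pull back the resulting divisor $\Theta\sim_\Q tL_Z$, $t\le12k/\lambda_{w+1}$, to $F\times F$, and apply subadjunction to $\wt W$. Then $tL_Z-K_{W'}$, and so also $tL_Z-H$, is pseudo-effective up to a divisor exceptional over $\wt W^\nu$. As $H$ is nef, the negativity lemma shows that $tL_Z-H$ is itself pseudo-effective. Both divisors come from a model of $W$, so
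\[
r_w(p)^{-w}\le H^w\le t^w\,L_Z^w\cdot W\le3^{2k}(2k)!\,(12k\lambda_w/\lambda_{w+1})^w.
\]
Since $w<2k$, the claim follows from Theorem \ref{sesh}.

\smallskip\noindent\emph{Step 3: counting symmetric differentials.}
Subsheaves of $\Omega_Y$ pull back to subsheaves of $\Omega_F$. By Miyaoka's generic semipositivity theorem and $K_F\sim0$, they have non-positive $L$-degree. By Mehta--Ramanathan, $\mu_{\max}(\Omega_Y|_\Gamma)\le0$ for a general complete intersection curve $\Gamma\subset Y_{\rm reg}$ of members of some $|aL|$.

Filter the sections of $S^j\Omega\otimes\OO(mL)$ on $Y_{\rm reg}$ by their order along $\Gamma$. Only orders at most $m/a$ occur. On a curve, a bundle with $\mu_{\max}\le\delta$, $\delta\ge0$, has at most $(\delta+1)$ times its rank independent sections. So the space of sections has dimension at most
\[
\binom{j+k-1}{k-1}(m/a+1)^{k-1}(ma^{k-1}Nv+1).
\]
A fixed multiple of $L$ has an eigensection for each of the $N$ characters of $\ol G$. Multiplying by these eigensections, we get for large divisible $m$ and all $j$
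\begin{equation}\label{count}
\dim H^0(Y_{\rm reg},S^j\Omega\otimes\OO(2mL))^{\ol G}\le\binom{j+k-1}{k-1}(5m)^kv.
\end{equation}

\smallskip\noindent\emph{Step 4: the Wronskian.}
Put $s=\eps(L_Z)$ and $\ell=\fl{ms/2}$. Choose $r=\binom{\ell+2k}{2k}$ sections of $mL_Z$ that give a basis of the $\ell$-jets at a very general point, and view them on $Y\times Y$. The determinant of their $\ell$-jets is a non-zero section of $rmL_Z+bK_{Y\times Y}$ on the smooth locus, for some $b\ge0$.

Fix $h\in\ol G$. Its graph is invariant under the diagonal action. So the leading terms of our sections along the graph lie in the spaces \eqref{count}. Put $\nu=s^2/(200k^2v^{1/k})$. Vanishing to order $\nu m$ along the graph imposes at most $(1+o(1))(5\nu m^2)^kv$ conditions, and this is less than $r/2$ for large $m$. Changing basis, we see that the determinant vanishes along the graph to order at least $\frac r2(\nu m-\ell)$. This holds for every $h$.

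Restrict the determinant to $\{y\}\times Y$ for very general $y$. By the canonical bundle formula $-K_Y$ is $\Q$-effective. So we obtain an effective divisor $\Q$-linearly equivalent to $L$ on $Y$, with multiplicity at least $\frac12(\nu-s/2)$ at every point of $\ol Gy$. Pushing it forward to $Y/G$ gives
\[
\tfrac12(\nu-s/2)\le\tau(L)\le\tau(L_Z)\le Rs.
\]
Hence $s\le600k^2Rv^{1/k}$. By \eqref{mink}, $Nv^2\le(2k)!\,(Rs)^{2k}$, so $N\le(2k)!\,(600k^2R^2)^{2k}$. The order of $\zeta$ divides $Nq$, and the proposition follows.
\end{proof}

\subsection{Degenerations}

We first remove the boundary. The use of the dual complex follows Koll\'ar and Xu \cite{KX}.

\begin{lm}\label{toklt}
Let $(F,D)$ be a Calabi--Yau pair over $\KK$ of coregularity $s$, mapping onto a constant abelian variety $A$. There is an $s$-dimensional $F'$ over $\KK$, with canonical singularities and $K_{F'}\sim0$, that maps onto $A$ and satisfies $\wgt\omega_{F'}\equiv\wgt\omega_F$ modulo $\frac12\Z$.
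\end{lm}
\begin{proof}
Pass to a $\Q$-factorial dlt model. If $D=0$ we are done. Otherwise it is enough to find a Calabi--Yau pair of smaller dimension with the same coregularity, mapping onto $A$, and with the same weight modulo $\frac12\Z$.

Run a $K_F$-MMP to a Mori fibre space, and take a dlt model again. We get $F\to T$ over $A$, whose geometric generic fibre $(\Phi,D_\Phi)$ is rationally connected, of dimension $e$, with $D_\Phi\ne0$. Since $\OO(-D_\Phi)=\OO(K_\Phi)$, the reduced cohomology of $\OO_{D_\Phi}$ vanishes in degrees less than $e-1$. The cohomology of the dual complex of $D_\Phi$ injects into that of $\OO_{D_\Phi}$ (see \cite{KX}).

Suppose that $D_\Phi$ has no zero-dimensional stratum. Its dual complex then has dimension less than $e-1$, so it is $\Q$-acyclic. The same holds for its quotient by the absolute Galois group of $\ol\KK(T)$. By the Lefschetz fixed point theorem, a generator of $\Gal(\ol\KK/\KK)$ fixes a point of this quotient. This gives a geometrically integral lc centre $S\ne F$ defined over $\KK$ and dominating $T$. The residue of $\omega_F^2$ along $S$ is $u\omega_S^2$ with $u\in\KK^*$, so $(S,D_S)$ is as required.

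Suppose now that $D_\Phi$ has zero-dimensional strata. They are $\PP^1$-linked \cite[Thm.~4.40]{Ko13}, so we can normalize $\omega_\Phi$ to have residue $\pm1$ at all of them. Then $\omega_\Phi^2$ is defined over $\KK(T)$, and $\omega_F^2=\omega_\Phi^2\wedge\phi$ for a bicanonical form $\phi$ on $T$. Over $\ol\KK$ there is an lc centre $S$ that is generically finite and surjective over $T$, and on it $\phi$ pulls back to the residue of $\omega_F^2$. So $\wgt\phi=2\wgt\omega_F$.

Let $F''$ be the normalized double cover of $T$ given by $\omega''=\sqrt\phi$. If this cover is geometrically reducible, take instead $F''=T$ and $\omega''=\sqrt{u\phi}$ for suitable $u\in\KK^*$. Over $\ol\KK$ the map $S\to T$ lifts to $F''$, and $\omega''$ pulls back to a generator of $K_S+D_S$. By the ramification formula, $(F'',-\dv\omega'')$ is a Calabi--Yau pair crepant to $(S,D_S)$. It is as required.
\end{proof}

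Let $I(n):=\max_{1\le k\le n}J(n-k)^{C_1^k}$, where we take $C_1\ge1$.

\begin{lm}\label{irred}
Let $F/\KK$ be geometrically an irreducible Calabi--Yau or symplectic variety of dimension $n$, in the sense of \cite{HP}. Then $\den(\wgt\omega_F)\le nI(n)$.
\end{lm}
\begin{proof}
Take a model $\mathcal X$ as in \eqref{model}. Let $\mathcal X'$ be its normalized base change of sufficiently divisible degree $e$. The special fibre $X_0'$ is reduced, $\mathcal X'$ is klt, and $(\mathcal X',X'_0)$ is lc. The form $t^{-\wgt\omega_F}\omega_F\wedge dt/t$ generates $K_{\mathcal X'}+X_0'$. A generator $g$ of $\mu_e$ multiplies it by a root of unity $\zeta$ of order $\den(\wgt\omega_F)$. We may assume $\zeta\ne1$.

The fibre $X_0'$ is Du Bois, so $h^i(\OO_{X_0'})=h^i(\OO_F)$. If $n$ is odd, Serre duality shows that the Lefschetz number of $g$ on $\OO_{X_0'}$ is $1-\zeta^{-1}\ne0$. If $n$ is even, the cohomology lies in even degrees and has total dimension between $1$ and $n$. In both cases some $g^j$ with $1\le j\le n$ has non-zero Lefschetz number. So it fixes a point $x\in X'_0$ by \cite{BFQ}.

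Let $S$ be a component of $X_0$ through the image of $x$. Slightly decreasing the other components makes the pair plt, also after pull-back to $\mathcal X'$. So the preimage of $S$ is normal. Its unique component $S'$ through $x$ is preserved by $g^j$. Adjunction makes $S'$ a Calabi--Yau pair, whose generator is multiplied by $\zeta^j$.

If this pair is klt, then $S'=X_0'$. Thus $h^1(\OO_{S'})=0$ and Proposition \ref{auto} applies. Otherwise the pair has coregularity at most $n-1$, and Remark \ref{twist} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{denom}]
By Lemma \ref{toklt}, at the cost of a factor $2$ we may assume that $F$ is canonical, $D=0$ and $\dim F\le\dim A+n$. By \cite[Thm.~1.5]{HP}, $F_{\ol\KK}$ has a finite quasi-\'etale cover that is the product of an abelian variety and of irreducible Calabi--Yau or symplectic varieties. Let $F'$ be its Galois closure over $F$. As $\Gal(\ol\KK/\KK)$ is free procyclic, $F'\to F$ has a model over $\KK$.

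Let $F'\to A'$ be the Albanese map, and let $F'\to F_i$ be the Stein factorizations of the projections to the non-abelian factors. The $F_i$ are again irreducible Calabi--Yau or symplectic, and $F'\to A'\times\prod F_i$ is finite and quasi-\'etale. The maps $F'\to F_i$ correspond to the non-trivial indecomposable summands of the cotangent sheaf, which are pairwise non-isomorphic. So the Galois group permutes these maps (cf.\ \cite[\S3]{O2}).

Since $A'$ maps onto $A$, the dimensions $n_i=\dim F_i$ satisfy $\sum n_i\le n$, and $\dim A'-\dim A\le n$. Thus all the factors are defined over an extension of $\KK$ of degree at most $n!$. Over that extension the weight of $\omega_F$ is, modulo $\Z$, the sum of the weights of the factors.

For $A'$, the denominator of the weight is the order of an eigenvalue of the monodromy on the middle cohomology \cite[\S3]{FM}. The monodromy on $H^1(A',\Q)$ is trivial on a subspace of codimension at most $2n$. So this denominator divides the order of a torsion element of $\mathrm{GL}_{2n}(\Q)$, and is at most $3^{4n^2}$. By Lemma \ref{irred},
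\[
J(n)\le2\,n!\,3^{4n^2}\max_{\sum n_i\le n}\ \prod_in_iI(n_i).
\]
In particular $J(0)=2$. Take $C_0\ge4C_1$ and assume the theorem below $n$. Then $\log_2I(n_i)\le C_0^{n_i+1}/4$, and so $\log_2J(n)\le O(n^2)+C_0^{n+1}/4$. This closes the induction if $C_0$ is large.
\end{proof}

\section{The geometry of the quasi-Albanese morphism}\label{sec: dominant}

Dominance of $a_V$ will follow from the next statement.

\begin{prop}\label{dominant}
There is an absolute constant $C_2\ge2$ with the following property. Let $V$ be smooth and quasi-projective, with $\dim V=\ol q(V)=d$ and $\ol P_1(V)=1$. Suppose that the image of $a_V$ has codimension $c\ge1$. Then $\ol P_k(V)\ge2$ whenever:
\begin{itemize}
\item[(a)] $k>4d/b+8b^2+1$ for some integer $b$ with $1\le b\le c$; or
\item[(b)] $\log_2k\ge C_2^{\,c}$.
\end{itemize}
\end{prop}

The two parts are independent, and we give a subsection to each.

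\begin{set}
We denote by $\omega$ a non-zero section of $K_X+D$, and by $Z$ the closure of the image of $V$ in $G=A(V)$. Multiplication by $\omega$ shows that $\ol P_k(V)$ is non-decreasing in $k$. So we may assume $\ol P_2(V)=1$. By \cite[Prop.~2.1]{MPT}, the equalities $\ol P_1=\ol P_2=1$ imply that $V$ dominates the compact part of $G$.
\end{set}

\subsection{The estimate from the Gauss map}

Forgetting one torus coordinate lowers the codimension of the image of $Z$ by at most $1$. So some quotient of $G$ has an image of codimension exactly $b$. Among its further quotients in which the image is a proper subvariety, choose one that minimizes the ratio of dimension to codimension.

In this subsection $Z\subset G$ denotes this image, of dimension $n$ and codimension $h\le b$. As $Z$ generates $G$, we have
\[
0<\mu:=n/h\le d/b.
\]
We view the conormal space $N_z^*$ as a space of invariant $1$-forms on $G$. Each $w\in N_z^*$ has a second fundamental form $\mathrm{II}_w$, a symmetric bilinear form on $T_zZ$. For a subspace $W\subseteq N_z^*$, let $\rho(W)$ be the dimension of the span of all the linear forms $\mathrm{II}_w(\,\cdot\,,v)$, with $w\in W$ and $v\in T_zZ$.

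\begin{lm}\label{rank}
If $z$ is very general, then $\rho(W)\ge(\mu-h)\dim W$ for every $W\subseteq N_z^*$. Moreover the Gauss map of $Z$ is generically finite.
\end{lm}
\begin{proof}
Put $j=\dim W>0$. Let $F$ be a component through $z$ of $\{z'\in Z_{\rm reg}:W\subseteq N^*_{z'}\}$. The forms in $W$ vanish on $F$, hence on the subgroup $G_F$ generated by $F-F$. There are only countably many connected algebraic subgroups. So $Z$ is smooth at $z$ over its image $Z'\subset G/G_F$, and $W$ is conormal to $Z'$ at a smooth point. Then $Z'$ has codimension at least $j$, and minimality gives
\[
\operatorname{codim}_ZF\ge\dim Z'\ge j\mu.
\]
For $j=h$ this proves the last claim.

Near $z$, choose $j$-dimensional subspaces $W_{z'}\subseteq N^*_{z'}$ that minimize $\rho$ and vary holomorphically. Modulo $N^*_{z'}$, the differential of $z'\mapsto W_{z'}$ is given by $\mathrm{II}$. So its fibres have codimension at most $\rho(W_z)+jh$, and this number is at least $j\mu$.
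\end{proof}

Let $\ol Z$ be a smooth projective model of $Z$ on which the Gauss map and the map to $\ol G$ are morphisms. Let $L$ be the pull-back of the Pl\"ucker class. It is semiample and big.

\begin{lm}\label{points}
Let $z_1,z_2\in Z$ be very general and let $t>2\mu+4h^2$ be rational. There is an effective divisor $\Theta$ on $\ol Z$ such that $tL-\Theta$ is ample and $z_1,z_2$ are isolated points of the non-klt locus of $(\ol Z,\Theta)$.
\end{lm}
\begin{proof}
In linear coordinates on the Lie algebra of $G$, write $Z$ near $z=z_i$ as the graph of a map $\psi\colon(\CC^n,0)\to\CC^h$ with $\psi=O(|x|^2)$. The Pl\"ucker coordinates that vanish at $z$ generate the maximal ideal $\mathfrak m$. Those given by the $h\times h$ minors of $d\psi$ generate an ideal $\mathfrak a\subseteq\mathfrak m^h$.

We claim that $\operatorname{lct}_z\mathfrak a>\mu-2h$ if $\mu>2h$. Granting this, $\mathfrak a^{\mu-2h}\mathfrak m^{2h^2}$ has order at least $n$ at $z$, and is klt in a punctured neighbourhood. If $\mu\le2h$, then $n\le2h^2$ and we use $\mathfrak m^n$ instead. In both cases we get an isolated non-klt point with a multiple of $L$ at most $\mu+2h^2$. The ideals used for one point are trivial at the other. Adding the two divisors and using that $L$ is big proves the lemma.

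To prove the claim, rescale $x$. By semicontinuity we may replace $d\psi$ by its linear part $w\mapsto\mathrm{II}_w(x,\cdot\,)$. By Musta\c t\u a's formula \cite{Mu}, it is enough to show that the arcs $x\in\CC[[s]]^n$ along which $\mathfrak a$ has order at least $e$ have codimension at least $e(\mu-2h+1)$.

For such an arc, Smith normal form gives a basis $w_1,\dots,w_h$ of $N_z^*[[s]]$ and integers $e_1\ge\dots\ge e_h\ge e_{h+1}=0$ with sum $e$, such that
\[
\mathrm{II}_{w_j}(x,\cdot\,)\equiv0\pmod{s^{e_j}}.
\]
These conditions depend only on the lattice spanned by the $s^{-e_j}w_j$. Such lattices form a family of dimension $e(h-1)$. For a fixed lattice the conditions are linear in $x$. Let $W_j$ be the span of $w_1(0),\dots,w_j(0)$. Select successively $\rho(W_j)-\rho(W_{j-1})$ equations of index $j$ that are independent modulo $s$. By Lemma \ref{rank}, the codimension is at least
\[
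\sum_j(e_j-e_{j+1})\rho(W_j)\ge(\mu-h)e.
\]
Subtracting $e(h-1)$ gives the claim.
\end{proof}

We may assume that $V\to Z$ induces a morphism $f\colon X\to\ol Z$. Whenever we blow up $X$ we add the exceptional divisors to $D$; this does not change the log-plurigenera. Put $H=K_X+D$, and let $R\in|H|$ be the divisor of $\omega$.

\begin{lm}\label{wp}
For large divisible $\ell$, the base ideal of $|\ell(H-\frac12L)|$ has order at most $\ell\ord_ER$ along every divisor $E$ over $X$ that dominates $\ol Z$. In particular, the system is not empty.
\end{lm}
\begin{proof}
Let $X_N\to Z_N$ be obtained by pulling back along $[N]\colon\ol G\to\ol G$, choosing components and taking log resolutions. The adjoint of $X_N$ is the pull-back of $H$ up to an effective exceptional divisor.

Wedge products of invariant forms show that $K_{Z_N}+\Delta_N-L$ is effective, where $\Delta_N$ is the reduced preimage of the boundary. Also, $N\Delta_N$ is at most the pull-back from $\ol Z$ of the boundary of $\ol G$. So $K_{Z_N}-\frac12L$ is big for large $N$.

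The direct images of the multiples of $H-K_{Z_N}$ on $Z_N$ are weakly positive \cite[Thm.~1.1]{Fu17}. As usual we choose the models so that divisors of $X_N$ with image of codimension at least $2$ in $Z_N$ are exceptional over $X$. Weak positivity then shows that some power $\omega^\ell$ is a $\CC(Z_N)$-linear combination of global sections $s_i$ of $\ell(H-\frac12L)$ on $X_N$.

The Galois group of $X_N\to X$ is abelian and killed by $N$. So we may take the $s_i$ to be eigenvectors. The $s_i^N$ descend to $X$ and give the required inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{dominant}(a)]
Take $\ell>k$ in Lemma \ref{wp} and resolve the base ideal. A general member gives an effective $\Gamma\sim_\Q H-\frac12L$. Its horizontal part is at most $R+\frac1\ell\Gamma_0$, where $\Gamma_0$ is a general member of a free system. We may assume that $D+R+\Gamma$ has snc support. Fix a dense open set $Z^0\subset\ol Z$ over which $f$ is smooth and this divisor is relatively snc. Over $Z^0$, and for $0<\delta\ll1$,
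\[
Q:=\fl{(1-\delta)D+(k-1)\Gamma}\le(k-1)R.
\]
So $\mathcal E:=f_*\OO(kH-Q)$ is non-zero. Shrink $Z^0$ so that all the sheaves $R^if_*\OO(kH-Q)$ are locally free.

Apply Lemma \ref{points} with $t=(k-1)/2$ and $z_1,z_2\in Z^0$. Then
\[
kH\sim_\Q K_X+D+(k-1)\Gamma+f^*\Theta+f^*(tL-\Theta).
\]
Let $\mathcal I$ be the multiplier ideal of $(1-\delta)D+(k-1)\Gamma+f^*\Theta$, and put $\mathcal F=f_*(\OO(kH)\otimes\mathcal I)$. For small $\delta$, the sheaf $\mathcal F$ is the direct image of a line bundle on a log resolution that is $\Q$-linearly equivalent to $K$ plus an snc boundary plus the pull-back of $tL-\Theta$. The Ambro--Fujino vanishing theorem \cite[Thm.~6.3]{Fu11} gives $H^1(\ol Z,\mathcal F)=0$.

Over $Z^0$ we have $\mathcal F=\mathcal E\otimes\mathcal J(\Theta)$. So $\mathcal F$ lies in a subsheaf of $f_*\OO(kH)$ with a quotient supported exactly at $z_1$ and $z_2$. It follows that $h^0(kH)\ge2$.
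\end{proof}

\subsection{The estimate from the Iitaka fibration}

\begin{proof}[Proof of Proposition \ref{dominant}(b)]
Again $G=A(V)$. Replace $(X,D)$ by a good minimal model, and let $X\to Y$ be the contraction defined by $K_X+D$. A general fibre $(\Phi,D_\Phi)$ is a Calabi--Yau pair, since $\omega$ restricts to a generator.

By Kawamata's theorem, the quasi-Albanese map of a variety with $\ol\kappa=0$ is dominant \cite{Ka81}. So the image of $\Phi$ in $G$ is dense in a coset of a quasi-abelian subvariety $G_0$. By countability, $G_0$ is the same for all general fibres. Thus $Z$ is $G_0$-invariant, and
\[
c=(\dim\Phi-\dim G_0)+(\dim Y-\dim Z/G_0),
\]
with both terms non-negative. Since $Z\ne G$ generates $G$, we have $\dim Y\ge\dim Z/G_0>0$.

Let $A_0$ be the compact part of $G_0$, and let $m_0$ be the dimension of its linear part. Apply Lemma \ref{flag} to $\Phi$. The model it produces has nef adjoint, so it is crepant birational to $(\Phi,D_\Phi)$. By part (iii), the coregularity is at most
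\[
\dim\Phi-m_0\le\dim A_0+c.
\]
Moreover, the Albanese map of $X$, followed by a suitable projection, maps every general $\Phi$ onto one fixed abelian variety isogenous to $A_0$. By Lemma \ref{cbf} with $q=1$, the base $Y$ carries a pair of level $p=J(c)$, with $H$ ample and $h^0(\fl{kH})=\ol P_k(V)$.

The induced map $Y\dashrightarrow G/G_0$ is a log map. Indeed, if $E\subset Y$ goes to the boundary, then a divisor of $X$ dominating $E$ lies in $D$, and so $a(E)=0$. This map dominates the compact part. After forgetting suitable torus coordinates it becomes dominant, with general fibres of dimension at most $c$.

By Proposition \ref{pencil}(b), $\ol P_k(V)\ge2$ for some $k\le10cp^2r_c(p^2)$. By Theorems \ref{sesh} and \ref{denom}, $\log_2k=O(10^cC_0^{c+1})$.
\end{proof}

The following construction proves Theorem \ref{Main}(b). Like the surface in \cite{MPT}, it is a diagonal quotient of a product. The second factor is a Calabi--Yau hypersurface built from Sylvester's sequence, of the kind used in \cite{ETW}.

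\begin{ex}\label{example}
Let $d\ge4$ and $c=\ce{\log_2\log_2(d+1)}$, so that $2\le c<d$. Put $s_0=2$, $s_{i+1}=s_0\cdots s_i+1$ and $N=s_0\cdots s_c$. Then $N\ge2^{2^c}\ge d+1$ and $\sum_{i\le c}1/s_i+1/N=1$. The hypersurface
\[
x_0^{s_0}+\dots+x_c^{s_c}+x_{c+1}^N=0\quad\text{in}\quad\PP(N/s_0,\dots,N/s_c,1)
\]
is well formed and quasi-smooth, with trivial canonical class. So it has canonical singularities. Let $\mu_N$ act on $x_{c+1}$, and let $F$ be an equivariant resolution. Then $\dim F=c$, $q(F)=0$, and $H^0(kK_F)=\CC\,\omega_F^k$. The residue formula shows that $\mu_N$ acts faithfully on $\omega_F$.

Let $Z\subset\PP^{d-c}$ be the complement of $d+1$ general hyperplanes $\Delta_i=\{\ell_i=0\}$, $0\le i\le d$. Then $\ol q(Z)=d$, and there is a logarithmic canonical form $\eta$ with divisor $c\Delta_0$. Write $cN=e_0+\dots+e_d$ with the integers $e_i$ as equal as possible. Then
\[
0\le\frac{e_i}N<\frac c{d+1}+\frac1N\le\frac{c+1}{d+1}.
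\]
Let $Z'\to Z$ be the $\mu_N$-torsor $y^N=\prod\ell_i^{e_i}/\ell_0^{cN}$, with the action chosen so that $y\,\omega_F$ is invariant. Put
\[
V=(Z'\times F)/\mu_N.
\]
This is a smooth connected quasi-projective variety of dimension $d$, and an $F$-bundle over $Z$. Since $q(F)=0$, all its logarithmic $1$-forms come from $Z$. Hence $\ol q(V)=d$, and the image of $a_V$ has dimension $d-c$.

The logarithmic $k$-canonical forms on $V$ are the invariant ones on $Z'\times F$. They have the form $u\,(y\,\eta\wedge\omega_F)^k$ with $u\in\CC(Z)$ and $\dv u+k\sum(e_i/N)\Delta_i\ge0$. Therefore
\[
\ol P_k(V)=h^0\Bigl(\PP^{d-c},\sum_i\fl{ke_i/N}\Delta_i\Bigr),
\]
which equals $1$ for $k\le(d+1)/(c+1)$.
\end{ex}

\section{Proof of Theorem A}\label{sec: main}

\begin{proof}[Proof of Theorem \ref{Main}]
Part (b) is Example \ref{example}. For (a), suppose that the image of $a_V$ has codimension $c\ge1$. For large $d$ put
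\[
b=\Bigl\lfloor\frac{\log\log d}{2\log C_2}\Bigr\rfloor\ge1.
\]
If $c\ge b$, Proposition \ref{dominant}(a) gives $\ol P_k(V)\ge2$ for all $k>4d/b+8b^2+1$, and this bound is $O(d/\log\log d)$. If $c<b$, Proposition \ref{dominant}(b) gives the same for all $k\ge2^{\sqrt{\log d}}$. For the finitely many remaining $d$, use Proposition \ref{dominant}(a) with $b=1$. If $C$ is large enough, each case contradicts the hypothesis. So $a_V$ is dominant, hence generically finite.

Baudin and Tirabassi prove in \cite{BT} that if $a_V$ is generically finite onto its image and $\ol P_2(V)=1$, then $a_V$ is an isomorphism away from a closed subset of $A(V)$ of codimension at least $2$. Since $\ol P_1\le\ol P_2\le\ol P_k$, their theorem applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{affine}]
A torus has the stated invariants. Conversely, Theorem \ref{Main}(a) and normality give $\OO(V)=\OO(A(V))$. The affinization of $A(V)$ is therefore a $d$-dimensional torus, and it equals $\operatorname{Spec}\OO(V)=V$.
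\end{proof}

\end{document}
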